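\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\AAA}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\bO}{\breve{\mathcal O}}
\newcommand{\bK}{\breve K}
\newcommand{\bv}{\mathbf v}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\Kum}{\mathrm{Kum}}
\DeclareMathOperator{\conj}{Conj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
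\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\leng}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title[The wild McKay correspondence for integral representations]{The wild McKay correspondence for integral representations in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the quotient of affine space by a finite group $G$ acting linearly over the integers of a local field $K$ of residue characteristic $p$. When the Sylow $p$-subgroups of $G$ have order $p$, we determine the $\bv$-function and the stringy point count for every such action. In characteristic $p$ we also obtain the stringy motive. This extends the formula of Tavernier and Yasuda for metacyclic groups acting over the residue field. When $K$ has characteristic zero, we determine the stringy Euler number for every finite group: it is the number of irreducible characters of $G$ with values in the maximal unramified extension of $K$. Thus Batyrev's formula, which fails for wild quotients in characteristic $p$, holds in mixed characteristic once $K$ contains the character values.
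\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent For a finite subgroup $G\subset SL_d(\CC)$, the stringy Euler number of $\AAA^d_\CC/G$ is the number $\#\conj(G)$ of conjugacy classes \cite{Bat,DL}. This is Batyrev's formula, and it can fail when the characteristic $p$ of the base field divides $\#G$. Tavernier and Yasuda \cite{TY} computed the stringy motive of $V/G$ for $G=\ZZ/p\ZZ\rtimes\ZZ/l\ZZ$, $p\nmid l$, and a representation $V$ over an algebraically closed field of characteristic $p$. They found the stringy Euler number
\[
\frac{lD_V}{D_V-p+1},\qquad D_V=\sum_s\frac{d_s(d_s-1)}2\geq p,
\]
where the $d_s$ are the sizes of the Jordan blocks of an element of order $p$.

The wild McKay correspondence holds in a wider setting. Let $K$ be a non-archimedean local field with integers $\OO$, residue field $\FF_q$ of characteristic $p$, and absolute Galois group $\Gamma$. A \emph{$G$-lattice} is an $\OO G$-module $V$ which is free of finite rank $d$ over $\OO$. For faithful $V$, let $X=\AAA^d_\OO/G$. We equip $X$ with the $\QQ$-divisor that makes the quotient map crepant; it is zero if that map is \'etale in codimension one. Yasuda \cite[Thm.~1.1 and \S8]{Y17} proved that the stringy point count of $X$ is
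\begin{equation}\label{eq:mckay}
\#_{\st}X=\frac1{\#G}\sum_{\rho\in\Hom(\Gamma,G)}q^{d-\bv_V(\rho)},
\end{equation}
where $\bv_V$ is the $\bv$-function of Definition \ref{def:v}. A representation over the residue field gives a \emph{constant} lattice over a power series ring, and this is the case treated in \cite{TY}.

We extend the formula of \cite{TY} to all local fields, all lattices, and all groups with Sylow $p$-subgroups of order $p$. In characteristic zero we compute the stringy Euler number with no restriction on the group.

\subsection{$\bv$-functions}
Let $v$ be the normalised valuation of $K$, and put $e=v(p)\leq\infty$. Let $I\subset\Gamma$ be the inertia group, and let $\iota\in I$ generate a complement to wild inertia. An element $\tau\in G$ of order prime to $p$ splits $V$, after unramified base change, into eigenlattices $V_a$ indexed by rational numbers $0\leq a<1$. We have $\age(\tau)=\sum_a a\rank V_a$; see \S\ref{sec:notation} for the conventions.

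\begin{thm}[Theorem \ref{thm:v}]\label{thm:introv}
Let $V$ be any $G$-lattice. Suppose that $\rho$ maps wild inertia onto a group $\langle\sigma\rangle$ of order $p$. Put $\tau=\rho(\iota)$, and let $j/(p-1)$ be the last upper ramification jump of $\rho$. If $j<pe$, then $\bv_V(\rho)$ equals
\begin{equation}\label{eq:v}
\bv_V(\tau,j):=\age(\tau)+\sum_a\leng\bigl(V_a/V_a(j)\bigr),
\end{equation}
where
\[
V_a(j)=\Bigl\{w\in V_a:\ v\bigl((\sigma-1)^iw\bigr)\geq\frac{ij}{p(p-1)}-a\ \text{ for }0<i<p\Bigr\}.
\]
\end{thm}

\noindent The only other possibility is $j=pe$, in characteristic zero. Then $\rho$ singles out a generator $\sigma$, and $\bv_V(\rho)$ is the explicit number $\bv^{\Kum}_V(\sigma,\tau)$ of Definition \ref{def:kummer}.

The computation in \cite{TY} starts from the finite list of indecomposable representations. Lattices have no such list in general, and our proof does not decompose $V$. Earlier computations for constant lattices include $\ZZ/p\ZZ$ \cite{Y14}, $\ZZ/p^n\ZZ$ \cite{TaY}, and certain groups with a tame abelian normal subgroup \cite{Yam,Fan}. Wood and Yasuda treated permutation lattices \cite{WY1}, and examples of non-constant lattices \cite{WY2}. The mixed characteristic problem is raised in \cite[\S7]{Yopen}.

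\subsection{The wild McKay correspondence}\label{sec:introformula}
Suppose that a Sylow $p$-subgroup $P$ of $G$ has order $p$. Write $N_G(P)=P\rtimes T$, and define $\theta\colon T\to\FF_p^\times$ by $\tau\sigma\tau^{-1}=\sigma^{\theta(\tau)}$ for $\sigma\in P$. With the roots of unity $\zeta^a$ of \S\ref{sec:notation}, put
\[
J(\tau)=\{j\in\ZZ:\ 0<j<pe,\ p\nmid j,\ \theta(\tau)=\zeta^{-j/(p-1)}\}.
\]
The last condition prescribes $j$ modulo $p-1$. In characteristic zero, let $\omega\colon\Gamma\to\FF_p^\times$ be the cyclotomic character, and let $\mathcal K$ be the set of $T$-conjugacy classes of pairs $(\sigma,\tau)\in(P\setminus\{1\})\times T$ with $\theta(\tau)=\omega(\iota)$. In characteristic $p$, put $\mathcal K=\emptyset$. We write $\conj^{\tame}(G)$ for the set of classes of elements of order prime to $p$.

After an unramified extension of $K$, we may assume that
\begin{equation}\label{eq:large}
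\begin{gathered}
q\equiv1\pmod{\#G/p},\\
K(\zeta_p)/K\text{ is totally ramified if }\operatorname{char}K=0.
\end{gathered}
\end{equation}

\begin{thm}\label{thm:count}
Let $G$ have Sylow $p$-subgroups of order $p$, and assume \eqref{eq:large}. For every faithful $G$-lattice $V$,
\begin{equation}\label{eq:main}
\begin{split}
\#_{\st}X={}&\sum_{[g]\in\conj^{\tame}(G)}q^{d-\age(g)}
+(q-1)\sum_{[\tau]\in\conj(T)}\ \sum_{j\in J(\tau)}q^{d+\lfloor j/p\rfloor-\bv_V(\tau,j)}\\
&+\sum_{[\sigma,\tau]\in\mathcal K}q^{d+e-\bv_V^{\Kum}(\sigma,\tau)}.
\end{split}
\end{equation}
In characteristic zero the sums are finite. In characteristic $p$, define $D_V$ by the Jordan blocks of a generator of $P$ on $V\otimes K$. Then the series converges if and only if $D_V\geq p$, and it is summed by \eqref{eq:summed}.

For a lattice over $\kappa[[t]]$, with $\kappa$ algebraically closed of characteristic $p$, the same formula with $\LL=[\AAA^1]$ in place of $q$ gives the stringy motive.
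\end{thm}

\noindent For $G=\ZZ/p\ZZ\rtimes\ZZ/l\ZZ$ and constant $V$, the last assertion is \cite[Thm.~1.2]{TY}; we compare the formulas in \S\ref{sec:count}.

\subsection{Stringy Euler numbers}
The stringy Euler number $e_{\st}(X)$ is obtained by taking the stringy point count over the unramified extension of degree $n$ and setting $n=0$ (Definition \ref{def:euler}). In \eqref{eq:main} this means setting $q=1$ after summation. Let $\Irr(G)$ be the set of irreducible characters of $G$ over $\bar K$.

\begin{thm}\label{thm:euler}
Let $V$ be a faithful $G$-lattice.
\begin{enumerate}
\item If $K$ has characteristic zero and $G$ is any finite group, then $e_{\st}(X)$ exists and
\[
e_{\st}(X)=\#\Irr(G)^I.
\]
In particular, $e_{\st}(X)=\#\conj(G)$ if and only if the character values of $G$ generate an unramified extension of $K$.
\item If $K$ has characteristic $p$, the Sylow $p$-subgroups have order $p$, and $D_V\geq p$, then
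\[
e_{\st}(X)=\#\conj^{\tame}(G)+\frac{(p-1)\,\#\conj(T)}{D_V-p+1}.
\]
\end{enumerate}
\end{thm}

\noindent So the dependence on the representation found in \cite{TY} disappears in mixed characteristic. Part (1) includes $p=2$ and assumes no resolution of singularities. When a crepant resolution exists, it gives the following answer to the mixed characteristic version of a problem in \cite[\S4]{Yopen}.

\begin{cor}\label{cor:crepant}
Let $K$ have characteristic zero, and let $\AAA^d_\OO\to X$ be \'etale in codimension one. Let $Y\to X$ be projective, birational and crepant, with $Y$ regular. Then the geometric special fibre of the $\OO$-smooth locus of $Y$ has $\ell$-adic Euler characteristic $\#\Irr(G)^I$.
\end{cor}

\noindent The proof of (1) has three steps. A constructibility argument removes the lattice from the problem. An induction theorem then reduces it to groups whose commutator subgroup is a $p$-group. For these groups we count torsors by a character formula. Counting by characters in this way goes back to Yamagishi \cite{Yamagishi}, who treated $p$-groups; see also \cite{GB}.

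When $p^2\mid\#G$, we give no closed formula for the whole point count, and no Euler number formula in characteristic $p$. Already for $(\ZZ/p\ZZ)^2$, the ramification filtration does not determine the $\bv$-function; see \cite[\S7]{Yopen}.

\subsection{Structure}
Section \ref{sec:reps} contains the representation theory. Section \ref{sec:moduli} describes and counts the torsors. In Section \ref{sec:v} we compute the $\bv$-function. In Section \ref{sec:stringy} we prove Theorems \ref{thm:count} and \ref{thm:euler} and work out two examples.

\subsection{Notation}\label{sec:notation}
We fix a uniformiser $t$ of $K$. Let $K_n$ be the unramified extension of degree $n$. Let $\bK$ be the completion of the maximal unramified extension, with integers $\bO$; its absolute Galois group is $I$. We extend $v$ to all these fields and their algebraic extensions. Homomorphisms and cochains are continuous. An element of order prime to $p$ is called \emph{$p$-regular}.

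Fix an integer $m$ prime to $p$ and divisible by $p-1$ and by the prime-to-$p$ part of $\#G$. Put
\[
F=\bK(t^{1/m}),\qquad \zeta^a=t^a/\iota(t^a)\quad(a\in\tfrac1m\ZZ).
\]
We identify $\FF_p^\times$ with $\mu_{p-1}$. In characteristic zero we fix a primitive $p$-th root of unity $\zeta_p$. It lies in $F$, since $\QQ_p(\zeta_p)=\QQ_p((-p)^{1/(p-1)})$.

For $p$-regular $\tau$ and $a\in[0,1)\cap\frac1m\ZZ$, we let $V_a\subset V\otimes\bO$ be the $\zeta^a$-eigenlattice of $\tau$. The valuation of a vector is the least valuation of its coordinates in a basis of $V$. Lengths are taken over $\bO$.

\section{Integral representations and characters}\label{sec:reps}

\subsection{Lattices with an automorphism of order $p$}\label{sec:lattices}
Let $\sigma\in G$ have order $p$, put $\delta=\sigma-1$, and let $\tau$ be a $p$-regular element normalising $\langle\sigma\rangle$. In characteristic $p$, the numbers \eqref{eq:v} eventually grow at a rate that depends only on $V\otimes K$.

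\begin{lem}\label{lem:period}
Let $K$ have characteristic $p$. There is an integer $c\geq0$ such that
\[
\bv_V(\tau,j+p(p-1))=\bv_V(\tau,j)+D_V\qquad\text{for }j>cp(p-1).
\]
If $V$ is constant, we may take $c=0$.
\end{lem}

\begin{proof}
The kernels of the $\delta^i$ on $V\otimes\bO$ are saturated and $\tau$-stable, and $\delta^p=0$. Choose a $\tau$-stable complement $U_i$ to $\ker\delta^i$ in $\ker\delta^{i+1}$. Then $V\otimes\bO=\bigoplus_{i=0}^{p-1}U_i$ and $\sum_i i\rank U_i=D_V$. Since $\delta^i$ is injective on $U_i$, there is an integer $c$ with $v(\delta^iu)\leq v(u)+c$ for all $i$ and all $u\in U_i$. For constant $V$, choose the $U_i$ over the residue field and take $c=0$.

Let $x=j/(p(p-1))>c$. For $0\neq w=\sum u_i$ with $u_i\in U_i$, put $\mu=\min_i(v(\delta^iu_i)-ix)$. If $s>i$, then $\delta^su_i=0$. If $s<i$, then
\[
v(\delta^su_i)-sx\geq v(\delta^iu_i)-c-sx>\mu.
\]
Hence $\min_s(v(\delta^sw)-sx)=\mu$, and therefore
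\[
V_a(j)=\bigoplus_i\{u\in U_i\cap V_a:\ v(\delta^iu)\geq ix-a\}.
\]
The elementary divisors $t^{c_s}$ of $\delta^i\colon U_i\cap V_a\to V\otimes\bO$ satisfy $c_s\leq c\leq\lceil ix-a\rceil$ when $i\geq1$. So the $i$-th summand has colength $\sum_s(\lceil ix-a\rceil-c_s)$ in $U_i\cap V_a$. Replacing $x$ by $x+1$ increases this by $i\rank(U_i\cap V_a)$. The summand with $i=0$ has colength zero.
\end{proof}

In characteristic zero we need one more invariant. Suppose that $\tau\sigma\tau^{-1}=\sigma^{\omega(\iota)}$. Let $W\subset V\otimes\OO_F$ be the direct sum of the eigenlattices of $\sigma$. Each of them is stable under the semilinear operator $\tau\otimes\iota$, which has order dividing $m$. Let $\eta\in\mu_m$ satisfy $\eta^p=\zeta^{1/m}$. Lifting eigenvectors from the reduction of each eigenlattice, we get an $\OO_F$-basis $w_1,\dots,w_d$ of $W$ and integers $0\leq n_i<pm$ with
\[
\sigma w_i=\zeta_p^{n_i}w_i,\qquad(\tau\otimes\iota)w_i=\eta^{n_i}w_i.
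\]

\begin{defi}\label{def:kummer}
We put
\[
\bv_V^{\Kum}(\sigma,\tau)=v\bigl(\det(w_1,\dots,w_d)\bigr)+\frac1{pm}\sum_{i=1}^dn_i.
\]
\end{defi}

\noindent Neither term depends on the choice of basis.

\subsection{An induction theorem for unramified characters}
In this subsection $K$ has characteristic zero and $G$ is arbitrary. Let $\mathcal F$ be the set of subgroups $H\subset G$ such that $[H,H]$ is a $p$-group. The matrix $(\#(G/H)^S)$, indexed by conjugacy classes in $\mathcal F$, is triangular with non-zero diagonal. Hence there are $a_H\in\QQ$ with
\begin{equation}\label{eq:marks}
\sum_{H\in\mathcal F}a_H\,\#(G/H)^S=1\qquad\text{for all }S\in\mathcal F.
\end{equation}

\begin{prop}\label{prop:induction}
We have $\#\Irr(G)^I=\sum_{H\in\mathcal F}a_H\,\#\Irr(H)^I$.
\end{prop}

\noindent The proof is in the spirit of Webb's splitting theorem for Mackey functors \cite{Webb}. It uses two classical facts about a finite group $C$.
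\begin{itemize}
\item[(C)] Two finite $C$-sets have isomorphic permutation modules over a field of characteristic $p$ if and only if they have the same number of $S$-fixed points for every $S\subset C$ that is cyclic modulo a normal $p$-subgroup. This is Conlon's theorem \cite{Conlon}, \cite[\S81B]{CR}.
\item[(B)] An integer-valued class function on $C$ whose value at $g$ depends only on the $p$-regular part $g_{p'}$ is an $\bO$-linear combination of characters.
\end{itemize}
To see (B), note that the irreducible Brauer characters $\varphi$ have linearly independent reductions. So they form a basis of the $\bO$-valued functions on the $p$-regular classes. Each function $g\mapsto\varphi(g_{p'})$ is a virtual character \cite[\S\S18.2, 18.4]{SerreRep}.

\begin{proof}
For a finite $G$-set $\mathcal X$, consider the $G$-invariant functions $\phi(g,\xi)$ on the pairs $(g,\xi)\in G\times\mathcal X$ with $g\xi=\xi$. Let $R(\mathcal X)$ consist of those for which every $\phi(\cdot,\xi)$ is an $\bO$-linear combination of characters of the stabiliser $G_\xi$. The group $I$ acts $\bO$-linearly through the values, and it permutes the basis $\Irr(H)$ of $R(G/H)$.

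Clearing denominators in \eqref{eq:marks} and moving the negative terms gives two $G$-sets $\mathcal X$ and $\mathcal Y$ with $\#\mathcal X^S=\#\mathcal Y^S$ for all $S\in\mathcal F$. It suffices to show that $R(\mathcal X)\cong R(\mathcal Y)$ as $\bO[I]$-modules. Indeed, every finite quotient of $I$ is cyclic modulo a normal $p$-subgroup. So (C), applied modulo $t$, then shows that the two bases have equally many $I$-fixed elements.

Let $x\in G$ be $p$-regular. If $S\subset C_G(x)$ is cyclic modulo a normal $p$-subgroup, then $\langle x\rangle S\in\mathcal F$. By (C), the $C_G(x)$-modules $\FF_p[\mathcal X^x]$ and $\FF_p[\mathcal Y^x]$ are isomorphic. Choose $C_G(x)$-invariant integer matrices $A_x$ and $B_x$, indexed by $\mathcal Y^x\times\mathcal X^x$ and $\mathcal X^x\times\mathcal Y^x$, which are inverse modulo $p$. We do this compatibly with conjugation of $x$.

For $g\in G$ with $g_{p'}=x$, let $A_g$ and $B_g$ be the submatrices of $A_x$ and $B_x$ indexed by the fixed points of $g$. They are again inverse modulo $p$, because the non-trivial orbits of $g$ on $\mathcal X^x$ and $\mathcal Y^x$ have size divisible by $p$. Define
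\[
(A\phi)(g,\xi')=\sum_{\xi\in\mathcal X^g}A_g(\xi',\xi)\phi(g,\xi)\qquad(\xi'\in\mathcal Y^g).
\]
As a function on $G_{\xi'}$, this is a sum over the $G_{\xi'}$-orbits in $\mathcal X$. The orbit of $\xi$ contributes the class function induced from $g\mapsto A_g(\xi',\xi)\phi(g,\xi)$ on $G_{\xi'}\cap G_\xi$. By (B), we get $A\phi\in R(\mathcal Y)$. Define $B\colon R(\mathcal Y)\to R(\mathcal X)$ in the same way. Both maps commute with $I$.

The operator $BA-1$ raises the least valuation of the values of a function by at least $v(p)$. It is therefore topologically nilpotent on the finite free module $R(\mathcal X)$, and $BA$ is invertible. The same holds for $AB$, so $A$ is an isomorphism.
\end{proof}

\section{The moduli space of $G$-torsors}\label{sec:moduli}

\noindent Let $\Delta_G=\Hom(I,G)/G$ be the set of isomorphism classes of $G$-torsors over $\bK$.

\begin{defi}\label{def:v}
Let $\rho\colon I\to G$ factor through $\Gal(L/\bK)$. The \emph{tuning module} $\Xi=(V\otimes_\OO\OO_L)^I$ is free of rank $d$ over $\bO$. For a basis $\xi_1,\dots,\xi_d$ of it, put $\bv_V(\rho)=v(\det(\xi_1,\dots,\xi_d))$. For $\rho\colon\Gamma\to G$, put $\bv_V(\rho)=\bv_V(\rho|_I)$.
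\end{defi}

\noindent By unramified descent, this is the $\bv$-function of \cite{WY1,Y17}. If $M$ is the \'etale $\bK$-algebra of the torsor, then $\Xi=(V\otimes\OO_M)^G$, and $\#G\cdot\bv_V(\rho)$ is the valuation of the norm from $M$ of the determinant. If $\rho$ is tame, then $\Xi=\bigoplus_a t^aV_a$, so $\bv_V(\rho)=\age(\rho(\iota))$.

\subsection{Torsors with wild inertia of order $p$}\label{sec:ram}
Suppose that $\rho$ maps wild inertia onto $P=\langle\sigma\rangle$ of order $p$. Put $\tau=\rho(\iota)$ and write $\tau\sigma\tau^{-1}=\sigma^{\theta(\tau)}$. Let $L$ be the compositum of $F$ with the field cut out by $\rho|_I$. Then $\Gal(L/F)=P$ and $\Gal(L/\bK)=P\rtimes\langle\iota\rangle$, where $\iota$ has order $m$ on $L$.

Let $r$ be the ramification jump of $L/F$. The last upper jump of $\rho$ is $r/m$, and we call $j=(p-1)r/m$ the \emph{level} of $\rho$. The following is standard \cite[IV, \S2, Prop.~9]{SerreLF}, \cite[III, \S2]{FV}.

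\begin{lem}\label{lem:ram}
We have $\theta(\tau)=\zeta^{-r/m}$, so $j$ is an integer. Either $p\nmid j$ and $0<j<pe$, or $K$ has characteristic zero and $j=pe$. In the second case $L$ has a uniformiser $z$ with $z^p\in F$.
\end{lem}

\noindent In the second case, Kummer theory shows that $z$ is unique up to $\OO_F^\times$. We call the element $\sigma\in P$ with $\sigma z=\zeta_p^{-1}z$ the \emph{distinguished generator}.

\subsection{Counting local extensions}
Now let $P$, $T$ and $\theta$ be as in \S\ref{sec:introformula}. We count torsors of given level by the unit filtration, as in \cite{Dal}. For related counts in characteristic $p$, see \cite{TY,Seg}.

Multiplication by $p$ preserves congruence classes modulo $p-1$. So a class has as many members prime to $p$ in $[1,j]$ as it has members in $(j/p,j]$. It follows that
\begin{equation}\label{eq:dim}
\#\{j'\in J(\tau):j'\leq j\}=\lceil j/p\rceil\quad(j\in J(\tau)),\qquad\#J(\tau)=e.
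\end{equation}

\begin{prop}\label{prop:lifts}
Let $\bar\rho\colon\Gamma\to T$, and put $\tau=\bar\rho(\iota)$. The wildly ramified lifts $\Gamma\to P\rtimes T$ of $\bar\rho$ are the following.
\begin{enumerate}
\item For each $j\in J(\tau)$, there are $p(q-1)q^{\lfloor j/p\rfloor}$ lifts of level $j$.
\item If $\operatorname{char}K=0$ and $\theta\bar\rho=\omega$, then each generator of $P$ is the distinguished generator of $pq^e$ lifts of level $pe$.
\end{enumerate}
\end{prop}

\begin{proof}
The lifts are the cocycles with values in $P$, on which $\Gamma$ acts by $\psi=\theta\bar\rho$. Let $F_0=K_{p-1}(t^{1/(p-1)})$ be the maximal abelian extension of $K$ of exponent $p-1$, with group $\Sigma$. Restriction and class field theory give
\[
H^1(K,P)=\Hom_\Sigma(F_0^\times/F_0^{\times p},P).
\]
The level is the largest $j$ for which the homomorphism is non-trivial on the $j$-th unit group.

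The unit filtration of $F_0^\times/F_0^{\times p}$ has the following non-zero graded pieces \cite[I, \S\S5--6]{FV}, \cite{Dal}. The valuation gives $\ZZ/p\ZZ$ with trivial action. Each $0<j<pe$ prime to $p$ gives $\FF_{q^{p-1}}t^{j/(p-1)}$. In characteristic zero, $j=pe$ gives a copy of $\mu_p$. Over $\FF_q$, the module $\FF_{q^{p-1}}t^{j/(p-1)}$ is the sum of the characters of $\Sigma$ with value $\zeta^{-j/(p-1)}$ at $\iota$, each taken once.

The functor $\Hom_\Sigma(-,P)$ is exact. There are $\#H^0(K,P)$ tame classes, and each class contains $p/\#H^0(K,P)$ cocycles. So there are $p$ tame cocycles. Allowing a further level $j\in J(\tau)$ multiplies the number of cocycles by $q$. Allowing the level $pe$ multiplies it by $p$ if $\psi=\omega$, and no other level occurs. By \eqref{eq:dim} we get (1), and $p(p-1)q^e$ lifts of level $pe$ in (2). Scaling cocycles by $\FF_p^\times$ permutes the distinguished generators transitively.
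\end{proof}

\subsection{The moduli space in characteristic zero}
For the rest of this section $K$ has characteristic zero and $G$ is arbitrary. We only need a constructible structure on $\Delta_G$.

\begin{prop}\label{prop:moduli}
There is a constructible subset $\Delta$ of an affine space over $\FF_q$, with a Frobenius-equivariant bijection $\Delta_G\to\Delta(\bar\FF_q)$, such that the following holds. For every lattice $V$, the function $\bv_V$ takes finitely many values, and its fibres $\Delta^a$ are constructible over $\FF_q$. Moreover,
\begin{equation}\label{eq:points}
\#\Delta^a(\FF_{q^n})=\frac1{\#G}\#\{\rho\in\Hom(\Gamma_{K_n},G):\bv_V(\rho)=a\}.
\end{equation}
\end{prop}

\begin{proof}
Call a subset of $\bO^s$ \emph{diophantine} if it is a projection of the set of $\bO$-solutions of a finite polynomial system over $\OO$. The Greenberg functor identifies $(\bO/t^c)^s$ with the $\bar\FF_q$-points of an affine space over $\FF_q$. By Greenberg's theorem \cite{Gre}, a solution modulo $t^c$ lifts to $\bO$ as soon as it lifts modulo some fixed higher power of $t$. So the reduction modulo $t^c$ of a diophantine set is constructible over $\FF_q$.

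Put $h=\#G$. In characteristic zero, the discriminants of the \'etale $\bK$-algebras of degree $h$ have valuation at most some integer $b$ \cite[III, \S6]{SerreLF}. Let $\mathcal S$ be the set of tuples $(f,(f_g)_{g\in G})$ of polynomials over $\bO$ such that:
\begin{itemize}
\item $f$ is monic of degree $h$, its discriminant divides $t^b$, and $\deg f_g<h$;
\item the substitutions $z\mapsto f_g(z)$ define an action of $G$ on $B=\bO[z]/(f)$;
\item $f(Z)=\prod_g(Z-f_g(z))$ in $B[Z]$.
\end{itemize}
This set is diophantine. Each tuple defines a torsor $M=B[1/t]$ with $\OO_M\subset t^{-b}B$. Every torsor arises in this way, because the residue field is algebraically closed and so $\OO_M$ is monogenic.

Two tuples $(f,(f_g))$ and $(\hat f,(\hat f_g))$ define isomorphic torsors exactly when there is $y\in t^{-b}\hat B$ with $f(y)=0$ and $g(y)=f_g(y)$ for all $g$. This is a diophantine condition. It holds whenever the tuples agree modulo $t^c$, where $c=2b+1$. Indeed, in each field factor of $\hat M$, Hensel's lemma gives a root $y$ of $f$ with $v(y-\hat z)>b$. Then $g(y)$ and $f_g(y)$ are roots of $f$ whose difference has valuation greater than $b$ in each factor, so they are equal.

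Thus $\Delta_G$ is the quotient of the constructible set $\mathcal S\bmod t^c$ by a constructible equivalence relation, both defined over $\FF_q$. By elimination of imaginaries for algebraically closed fields \cite[\S3.2]{Mar}, the classes of such a relation are the fibres of a map to affine space whose graph is constructible over $\FF_q$. Let $\Delta$ be its image.

Let $(x_i)$ be a basis of $\OO_M$, and let $(y_i)$ be the dual basis for the trace form. Then $y_i\in t^{-b}\OO_M$, and $w=\sum_iy_i\sum_gg(w\otimes x_i)$ for $w\in V$. Hence $t^bV\subset\OO_M\Xi$, and $\bv_V$ takes values in $[0,db]\cap\frac1h\ZZ$. For $a$ in this set, the inequality $\bv_V\leq a$ says that there are $d$ vectors in $(V\otimes t^{-b}B)^G$ whose coordinates have integral characteristic polynomials and whose determinant has norm dividing $t^{ha}$. This is diophantine, so each $\Delta^a$ is constructible.

Finally, $\Gamma_{K_n}\cong I\rtimes\hat\ZZ$. A homomorphism $\rho_0\colon I\to G$ extends to $\Gamma_{K_n}$ exactly when its class is fixed by the $n$-th power of Frobenius. It then has $\#C_G(\rho_0(I))$ extensions. So each fixed class accounts for $\#G$ homomorphisms, which proves \eqref{eq:points}.
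\end{proof}

\subsection{The total number of torsors}
It remains to count all torsors for the groups in $\mathcal F$. We only need this over a sufficiently large unramified extension. Put $\|x\|=q^{-v(x)}$, and put $\varepsilon(b)=\exp(2\pi\sqrt{-1}\operatorname{inv}_Kb)$ for $b\in\Br K$.

We use Tate's theorems \cite[VII, \S\S2--3]{NSW}. For a finite $\Gamma$-module $A$ with dual $A^\vee=\Hom(A,\bar K^\times)$, the cup product $H^i(K,A)\times H^{2-i}(K,A^\vee)\to\Br K$ is perfect, and
\[
\#H^0(K,A)\,\#H^2(K,A)=\|\#A\|\,\#H^1(K,A).
\]

\begin{lem}\label{lem:mass}
Let $H$ be a finite group such that $[H,H]$ is a $p$-group. Suppose that $[K:\QQ_p]$ is even and that $\mu_r\subset K$ for every prime $r\leq\#H$ other than $p$. Then
\[
\frac{\#\Hom(\Gamma,H)}{\#H}=\sum_{\chi\in\Irr(H)^\Gamma}\varepsilon(\beta_\chi)\Bigl\|\frac{\dim\chi}{\#H}\Bigr\|,
\]
where the classes $\beta_\chi\in\Br K$ are compatible with finite extension of $K$.
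\end{lem}

\begin{proof}
\emph{Step 1: a statement suited to induction.}
Consider extensions $1\to H\to E\to\Gamma\to1$ with $\#H$ at most the given order. We require every chief factor of $E$ inside $H$ to be either of prime order, or a $p$-group on which $E$ acts through an abelian group. This holds for $E=H\times\Gamma$ in the lemma, because the normal $p$-subgroup $[H,H]$ acts trivially on simple modules in characteristic $p$. It passes to closed subgroups mapping onto $\Gamma$, and to quotients by normal subgroups contained in $H$.

Let $\beta\in H^2(E,\bar K^\times)$ be the class of an extension $\tilde E$ of $E$ by $\bar K^\times$. A tilde will denote the preimage in $\tilde E$. Let $\Irr(H,\beta)$ be the set of classes of irreducible $\bar K$-representations $(\chi,W_\chi)$ of $\tilde H$ on which $\bar K^\times$ acts by scalar multiplication. Conjugation and semilinear twisting give an action of $E/H=\Gamma$ on this set.

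Let $A\subset H$ be normal in $E$, and let $\vartheta\in\Irr(A,\beta)$ have stabilisers $E_\vartheta$ and $H_\vartheta$. Consider the pairs $(g,f)$, where $g\in\tilde E_\vartheta$ and $f$ is a $g$-semilinear bijection of $W_\vartheta$ with $f\vartheta(a)f^{-1}=\vartheta(gag^{-1})$ for $a\in\tilde A$. They form a group. By Schur's lemma, its quotient by the pairs $(a,\vartheta(a))$ is an extension of $E_\vartheta/A$ by $\bar K^\times=\{(c,1)\}$. Call its class $\beta_\vartheta$. Taking $A=H$ gives $\beta_\chi\in\Br K$ for each $\chi\in\Irr(H,\beta)^\Gamma$.

Define
\[
Z(E,\beta)=\frac1{\#H}\sum_s\varepsilon(s^*\beta),\qquad
Z'(E,\beta)=\sum_{\chi\in\Irr(H,\beta)^\Gamma}\varepsilon(\beta_\chi)\Bigl\|\frac{\dim\chi}{\#H}\Bigr\|,
\]
where $s$ runs over the finitely many homomorphic sections $\Gamma\to E$. We prove $Z=Z'$ by induction on $\#H$; the lemma is the case $E=H\times\Gamma$, $\beta=0$. For $H=1$ both sides are $\varepsilon(\beta)$. Adding to $\beta$ the inflation of $b\in\Br K$ multiplies both sides by $\varepsilon(b)$.

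\emph{Step 2: reduction to a minimal normal subgroup.}
Suppose that $1\neq A\subsetneq H$ is normal in $E$. By Clifford theory, $\chi\mapsto\chi'=\Hom_{\tilde A}(W_\vartheta,W_\chi)$ is an $E_\vartheta$-equivariant bijection from the $\chi$ lying over $\vartheta$ to $\Irr(H_\vartheta/A,\beta_\vartheta)$. It satisfies $\dim\chi=[H:H_\vartheta]\dim\vartheta\dim\chi'$. The representation $\chi$ is fixed by $\Gamma$ exactly when $E_\vartheta$ maps onto $\Gamma$ and $\chi'$ is fixed. In that case, pairs $(g,f)$ for $\chi$ and $(g,f_0)$ for $\vartheta$ give the pair $((g,f_0),\ \phi\mapsto f\phi f_0^{-1})$ for $\chi'$. Its class does not depend on $f_0$, and this identifies $\beta_\chi$ with $(\beta_\vartheta)_{\chi'}$. Hence
\begin{equation}\label{eq:clifford}
Z'(E,\beta)=\sum_\vartheta\frac{\#H_\vartheta}{\#H}\Bigl\|\frac{\dim\vartheta}{\#A}\Bigr\|Z'(E_\vartheta/A,\beta_\vartheta),
\end{equation}
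where the sum is over the $\vartheta$ for which $E_\vartheta$ maps onto $\Gamma$.

For a section $\bar s$ of $E/A$, let $E_{\bar s}\subset E$ be the preimage of $\bar s(\Gamma)$. The induction hypothesis for $E_{\bar s}$ gives
\[
Z(E,\beta)=\frac{\#A}{\#H}\sum_{\bar s}Z(E_{\bar s},\beta)
=\frac{\#A}{\#H}\sum_{\bar s}\ \sum_{\vartheta:\,E_{\bar s}\subset E_\vartheta}\varepsilon(\bar s^*\beta_\vartheta)\Bigl\|\frac{\dim\vartheta}{\#A}\Bigr\|.
\]
Exchanging the sums gives \eqref{eq:clifford} with $Z$ in place of $Z'$. The induction hypothesis for the groups $E_\vartheta/A$ now gives $Z=Z'$.

We may therefore assume that $H=A$ is a simple $\Gamma$-module. Commutators in $\tilde A$ give an equivariant alternating pairing $\langle\ ,\ \rangle\colon A\times A\to\bar K^\times$, which is trivial or non-degenerate. If $s_0$ is a section, the other sections are the $s_c=c\cdot s_0$ with $c\in Z^1(K,A)$. Multiplying lifts in $\tilde E$ shows that
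\[
s_c^*\beta=s_0^*\beta+\partial c.
\]
Here $\partial\colon H^1(K,A)\to\Br K$ is the connecting map of $1\to\bar K^\times\to\tilde A\to A\to1$, with $\Gamma$ acting through $s_0$.

\emph{Step 3: the pairing is trivial.}
Then $\Irr(A,\beta)$ is the $A^\vee$-torsor of splittings of the abelian extension $\tilde A$. Suppose that it has no fixed point. Then $Z'=0$. If there is a section, then $\partial$ is, up to sign, the cup product with the non-zero class of this torsor in $H^1(K,A^\vee)$. By duality, $\varepsilon\circ\partial$ is a non-trivial character. So $Z=0$ whether or not there is a section.

Suppose that $\chi_0$ is a fixed point. As $\chi_0$ is one-dimensional, $\beta$ is the inflation of $\beta_{\chi_0}$, so we may assume $\beta=0$. Then $\Irr(A,0)=A^\vee$ and $\beta_\chi=\chi_*[E]$, where $[E]\in H^2(K,A)$ is the class of $E$. If $[E]\neq0$, there is no section, and $Z'=0$ by duality. If $[E]=0$, then
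\[
Z=\frac{\#H^1(K,A)}{\#H^0(K,A)}=\frac{\#H^0(K,A^\vee)}{\|\#A\|}=Z'.
\]

\emph{Step 4: the pairing is non-degenerate.}
Now $A$ is not cyclic, so it is a $p$-group on which $\Gamma$ acts through an abelian group. Also $A\cong A^\vee$, so $H^0(K,A)=H^2(K,A)=0$. The set $\Irr(A,\beta)$ has one element $(\chi,W_\chi)$, and lifts of the elements of $A$ map to a basis of $\End W_\chi$. We may assume $\beta_\chi=0$. Then $\chi$ extends to a semilinear action of $\tilde E$ on $W_\chi$, and
\[
Z'=\|\#A\|^{-1/2}=\sqrt{\#H^1(K,A)}.
\]

The image of $\Gamma$ generates a field $\FF\subset\End A$, with $\dim_\FF A=1$. The adjoint of $\gamma\in\Gamma$ is $\omega(\gamma)\gamma^{-1}$, so adjunction gives an involution $\alpha\mapsto\bar\alpha$ of $\FF$. If it were trivial, then $\langle\alpha^2a,a\rangle=\langle\alpha a,\alpha a\rangle=1$ for all $\alpha$ and $a$. This contradicts non-degeneracy, since squares generate $\FF$ additively. Thus $\#\FF=p^{2f}$ for some $f$, and the group $\{u:u\bar u=1\}$ has order $p^f+1$. Choose $u$ in this group of prime order $r$. Then $\mu_r\subset K$.

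A central extension of $A$ by $\bar K^\times$ is determined by its commutator pairing. So $u$ lifts to an automorphism $\nu$ of $\tilde A$ that is trivial on $\bar K^\times$. The lifts form a torsor under the group $A$ of inner automorphisms, and $E$ permutes them by conjugation. An element $a\in A$ acts as translation by $(1-u)a$, so $A$ acts simply transitively. The stabiliser of $\nu$ is therefore the image of a section $s_0$. Also $\nu^r=1$, since it is an inner automorphism commuting with $\nu$.

We claim that $s_0^*\beta=0$. Choose $B\in GL(W_\chi)$ that induces $\nu$ by conjugation and satisfies $B^r=1$. Conjugation by $B$ permutes the lines of $\End W_\chi$ indexed by $A$, and fixes only the scalar line. Hence $\tr B\cdot\tr B^{-1}=1$. So $\tr B$ is a unit of $\ZZ[\mu_r]\subset K$, and the dimensions of the eigenspaces of $B$ have greatest common divisor $1$. An element of $\tilde E$ over $s_0(\Gamma)$ conjugates $B$ to a scalar multiple with the same trace, hence to $B$. It therefore preserves each eigenspace, as the eigenvalues lie in $K$. Taking determinants shows that the dimension of each eigenspace kills $s_0^*\beta$. This proves the claim.

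Thus $Z=\sum_{c\in H^1(K,A)}\varepsilon(\partial c)$. Since $\nu$ commutes with $\Gamma$, we have $\partial(uc)=\partial c$. By Zarhin's formula for the connecting map of a central extension (see \cite[\S2]{PR}),
\[
(c,c'):=\partial(c+c')-\partial c-\partial c'
\]
is, up to sign, the cup product induced by the commutator pairing. It is symmetric and non-degenerate, and $(\alpha c,c')=(c,\bar\alpha c')$. So it is the trace of a non-degenerate hermitian form over $\FF$. The $\FF$-dimension of $H^1(K,A)$ is $[K:\QQ_p]$, which is even. Hence there is an $\FF$-subspace $\Lambda$ with $\Lambda=\Lambda^\perp$. On $\Lambda$ the map $\partial$ is additive and $u$-invariant, so it vanishes on $(1-u)\Lambda=\Lambda$. Every other coset of $\Lambda$ contributes zero to $Z$. Therefore $Z=\#\Lambda=Z'$.
\end{proof}

\section{$\bv$-functions of lattices}\label{sec:v}

\noindent We keep the notation of \S\ref{sec:ram}, in either characteristic.

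\subsection{Torsors of level less than $pe$}
The operator $\sigma-1$ shifts most valuations in $L$ by a fixed amount. This classical fact is the simplest case of a Galois scaffold \cite{BCE}. We use it to identify the tuning module with a lattice inside $V\otimes F$.

\begin{thm}\label{thm:v}
If $\rho$ has level $j<pe$ and $\tau=\rho(\iota)$, then $\bv_V(\rho)=\bv_V(\tau,j)$.
\end{thm}

\begin{proof}
Choose a uniformiser $z$ of $L$ that is an eigenvector of $\iota$; this is possible because $p\nmid m$. Put
\[
x=v(\sigma z/z-1)=\frac r{pm}=\frac j{p(p-1)}.
\]
Let $\lambda\colon L=\bigoplus_{i=0}^{p-1}Fz^i\to F$ be the projection to the summand $i=0$. It commutes with $\iota$. Let $\delta_L=\sigma^{-1}-1$, acting on $L$. The $z^i$ have distinct valuations modulo $\frac1m\ZZ$, and $v(\delta_Lz^i)=v(z^i)+x$ for $0<i<p$. So for $y\in L^\times$,
\begin{align*}
v(\lambda y)&\geq v(y),&&\text{with equality if }v(y)\in\tfrac1m\ZZ,\\
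v(\delta_Ly)&\geq v(y)+x,&&\text{with equality if }v(y)\notin\tfrac1m\ZZ.
\end{align*}
Since $p\nmid r$, exactly one $i\in\{0,\dots,p-1\}$ has $v(y)+ix\in\frac1m\ZZ$. For that $i$ we get $v(\lambda\delta_L^iy)=v(y)+ix$. Hence
\[
v(y)=\min_{0\leq i<p}\bigl(v(\lambda\delta_L^iy)-ix\bigr).
\]

Let $U$ be a finite-dimensional $F[P]$-module with a chosen basis. On a vector $\xi\in(U\otimes_FL)^P$, the operators $1\otimes\delta_L$ and $(\sigma-1)\otimes1$ agree, and so do their powers. Applying the last formula to each coordinate gives
\begin{equation}\label{eq:norm}
v(\xi)=\min_{0\leq i<p}\bigl(v((\sigma-1)^i\lambda\xi)-ix\bigr).
\end{equation}
In particular $\lambda\colon(U\otimes_FL)^P\to U$ is injective. By Galois descent it is bijective, and its inverse extends to an $L$-linear automorphism $\Theta_U$ of $U\otimes_FL$.

We claim that $\det\Theta_U$ is a unit. As $\Theta_U$ is functorial in $U$, its determinant is multiplicative in exact sequences. So we may take $U$ to be simple. Then $U$ is one-dimensional, and $\sigma$ acts by a scalar $\alpha$ with $\alpha^p=1$. Either $\alpha=1$, or $v(\alpha-1)=e/(p-1)>x$. In both cases \eqref{eq:norm} gives $v(\xi)=v(\lambda\xi)$, which proves the claim.

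Take $U=V\otimes F$. By the claim, $\bv_V(\rho)$ is the valuation of the determinant of a basis of $\lambda(\Xi)$. Since $\lambda$ commutes with $\iota$, the lattice $\lambda(\Xi)$ consists of the $w\in U^{\tau\otimes\iota}$ with $v((\sigma-1)^iw)\geq ix$ for $0\leq i<p$. The invariants of $\tau\otimes\iota$ are the sums $w=\sum_at^aw_a$ with $w_a\in V_a\otimes\bK$. The exponents $a$ are distinct modulo $\ZZ$, so
\[
v((\sigma-1)^iw)=\min_a\bigl(a+v((\sigma-1)^iw_a)\bigr).
\]
The condition for $i=0$ says that $w_a\in V_a$, and the others say that $w_a\in V_a(j)$. Thus $\lambda(\Xi)=\bigoplus_at^aV_a(j)$. Its determinant has valuation \eqref{eq:v}.
\end{proof}

\subsection{Torsors of level $pe$}

\begin{prop}\label{prop:kummer}
If $\rho$ has level $pe$ and distinguished generator $\sigma$, and $\tau=\rho(\iota)$, then $\bv_V(\rho)=\bv_V^{\Kum}(\sigma,\tau)$.
\end{prop}

\begin{proof}
Since $v(\zeta_p-1)=e/(p-1)$, we have $\omega(\iota)=\zeta^{-e/(p-1)}$. This is $\theta(\tau)$ by Lemma \ref{lem:ram}, so Definition \ref{def:kummer} applies. Take $z$ as in that lemma. By its uniqueness, $\OO_Fz$ is stable under $\iota$, and we may choose $z$ to be an eigenvector. As $z^p$ is a uniformiser of $F$, we get $\iota z=\eta^{-1}z$.

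We have $\OO_L=\bigoplus_{i=0}^{p-1}\OO_Fz^i$ and $\sigma z=\zeta_p^{-1}z$. So the coefficient of $z^i$ in a $P$-invariant vector of $V\otimes\OO_L$ lies in the $\zeta_p^i$-eigenlattice of $\sigma$. Hence $\Xi\subset W\otimes_{\OO_F}\OO_L$. The vectors $w_iz^{n_i}$ are invariant, so they form a $\bK$-basis of $\Xi\otimes\bK$. Since $0\leq v(z^{n_i})=n_i/(pm)<1$, they form an $\bO$-basis of $\Xi$.
\end{proof}

\section{Stringy motives and Euler numbers}\label{sec:stringy}

\subsection{The stringy point count and the stringy motive}\label{sec:count}
Over $\kappa[[t]]$, the motivic form of \eqref{eq:mckay} is $M_{\st}(X)=\int_{\Delta_G}\LL^{d-\bv_V}$ \cite{Y24}. Here $\Delta_G$ is the moduli space of $G$-torsors over $\kappa((t))$. The integral lies in a completed Grothendieck ring in which geometrically bijective morphisms preserve classes, and in which a quotient of $\AAA^s$ by a finite linear group has class $\LL^s$.

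\begin{proof}[Proof of Theorem \ref{thm:count}]
Choose a Frobenius lift $\Phi\in\Gamma$. By \eqref{eq:large}, we may take $\omega(\Phi)=1$ in characteristic zero. Also by \eqref{eq:large}, a tame homomorphism to $G$ or to $T$ is the same as a commuting pair $(\rho(\iota),\rho(\Phi))$ with $p$-regular first entry. So the tame homomorphisms contribute the first sum of \eqref{eq:main} to \eqref{eq:mckay}.

A wild homomorphism maps wild inertia onto a Sylow $p$-subgroup, and its image normalises that subgroup. Hence the wild part of \eqref{eq:mckay} is
\[
\frac1{p\,\#T}\sum_{\bar\rho\colon\Gamma\to T}\ \sum_\rho q^{d-\bv_V(\rho)},
\]
where $\rho$ runs over the wild lifts of $\bar\rho$ to $P\rtimes T$. The element $\rho(\iota)$ is $P$-conjugate to $\tau=\bar\rho(\iota)$. Conjugation by $P$ preserves the $\bv$-function, the level and the distinguished generator.

There are $\#C_T(\tau)$ homomorphisms $\bar\rho$ with a given $\tau$. So Proposition \ref{prop:lifts}(1) and Theorem \ref{thm:v} give the second sum. For the third, $\theta\bar\rho=\omega$ means that $\theta(\tau)=\omega(\iota)$ and $\bar\rho(\Phi)\in C_T(\tau)\cap\ker\theta$. This group is the stabiliser in $T$ of $(\sigma,\tau)$, for any generator $\sigma$ of $P$. Proposition \ref{prop:lifts}(2) and Proposition \ref{prop:kummer} now give one term for each class in $\mathcal K$. This proves \eqref{eq:main}.

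In characteristic $p$, put $b_j=\lfloor j/p\rfloor-\bv_V(\tau,j)$, and put $j_0=cp(p-1)$ with $c$ as in Lemma \ref{lem:period}. Then $b_{j+p(p-1)}=b_j+p-1-D_V$ for $j>j_0$. So the series converges exactly when $D_V\geq p$, and in that case
\begin{equation}\label{eq:summed}
\sum_{j\in J(\tau)}q^{b_j}=\sum_{\substack{j\in J(\tau)\\ j\leq j_0}}q^{b_j}
+\frac1{1-q^{p-1-D_V}}\sum_{\substack{j\in J(\tau)\\ j_0<j\leq j_0+p(p-1)}}q^{b_j}.
\end{equation}

Finally, consider a lattice over $\kappa[[t]]$. Lemmas \ref{lem:period} and \ref{lem:ram} and Theorem \ref{thm:v} hold with $\kappa((t))$ in place of $\bK$, with the same proofs. The tame torsors give one point of $\Delta_G$ for each tame class. A wild torsor is given by a class $[\tau]\in\conj(T)$ and a non-zero element of $H^1(\kappa((t)),P)$ modulo $C_T(\tau)$, where $\iota$ acts on $P$ by $\theta(\tau)$. Artin--Schreier theory over $\kappa((t^{1/(p-1)}))$ identifies this cohomology group with the space of polynomials
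\[
\sum_{j\in J(\tau)}c_jt^{-j/(p-1)}.
\]
The group $C_T(\tau)$ acts by scalars, and the level is the largest $j$ with $c_j\neq0$. The Artin--Schreier equation gives a family of torsors over this space, and the description holds over every algebraically closed extension of $\kappa$. By \eqref{eq:dim}, the locus of level $j$ therefore has class
\[
\bigl[(\AAA^{\lceil j/p\rceil}\setminus\AAA^{\lfloor j/p\rfloor})/C_T(\tau)\bigr]=(\LL-1)\LL^{\lfloor j/p\rfloor}.
\]
This gives \eqref{eq:main} and \eqref{eq:summed} with $\LL$ in place of $q$.
\end{proof}

To recover \cite[Thm.~1.2]{TY}, take $G=P\rtimes T$ with $T$ cyclic, and take $V$ constant, so that $j_0=0$. If $\tau$ has order $n$, the lower jump used there is $r=nj/(p-1)$. The dimension of a stratum is given there as the number of positive integers $r'\leq r$ with $p\nmid r'$ and $r'\equiv r\pmod n$. This number is $\lceil j/p\rceil$. The expression with floor functions printed for it in \cite{TY} is sometimes larger by one, for instance when $(p,n,r)=(5,2,7)$, and should be replaced by $\lceil j/p\rceil$.

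\subsection{The stringy Euler number}
An \emph{exponential sum} is a function $A(n)=\sum_ic_i\alpha_i^n$, with finitely many $c_i\in\CC$ and $\alpha_i\in\CC^\times$. By the Vandermonde determinant, an exponential sum that vanishes at all sufficiently divisible $n>0$ also vanishes at $0$. So the following definition, modelled on the admissible functions of \cite{WY2}, is independent of choices. It is also unchanged by unramified extension of $K$.

\begin{defi}\label{def:euler}
Let $X_n=X\otimes\OO_{K_n}$. Suppose that $B(n)\,\#_{\st}X_n=A(n)$ for all sufficiently divisible $n$, where $A$ and $B$ are exponential sums with $B(0)\neq0$. The \emph{stringy Euler number} is $e_{\st}(X)=A(0)/B(0)$.
\end{defi}

\noindent By the Grothendieck--Lefschetz formula, the number of $\FF_{q^n}$-points of a constructible set is an exponential sum. Its value at $0$ is the compactly supported $\ell$-adic Euler characteristic.

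\begin{proof}[Proof of Theorem \ref{thm:euler}]
For (2), apply \eqref{eq:main} and \eqref{eq:summed} over each $K_n$, and set $q=1$. The factor $q-1$ kills the first sum on the right of \eqref{eq:summed}. The second sum has $p-1$ terms, and $(q-1)/(1-q^{p-1-D_V})$ takes the value $1/(D_V-p+1)$.

For (1), Proposition \ref{prop:moduli} and \eqref{eq:mckay} give
\[
\#_{\st}X_n=\sum_a\#\Delta^a(\FF_{q^n})\,q^{n(d-a)}.
\]
This is an exponential sum, so $e_{\st}(X)$ exists. It has the same value at $0$ as the exponential sum
\[
\#\Delta(\FF_{q^n})=\frac{\#\Hom(\Gamma_{K_n},G)}{\#G}.
\]

Replace $K$ by an unramified extension such that $q\equiv1\pmod m$, the hypotheses of Lemma \ref{lem:mass} hold for every $H\in\mathcal F$, and $\Irr(H)^\Gamma=\Irr(H)^I$ for these $H$. These conditions persist over each $K_n$. By the first condition, the image of any $\rho\colon\Gamma_{K_n}\to G$ is abelian modulo the image of wild inertia. So the image lies in $\mathcal F$. By \eqref{eq:marks} and Lemma \ref{lem:mass},
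\begin{align*}
\frac{\#\Hom(\Gamma_{K_n},G)}{\#G}
&=\sum_{H\in\mathcal F}\frac{a_H}{\#G}\sum_\rho\#(G/H)^{\operatorname{im}\rho}
=\sum_{H\in\mathcal F}a_H\frac{\#\Hom(\Gamma_{K_n},H)}{\#H}\\
&=\sum_{H\in\mathcal F}a_H\sum_{\chi\in\Irr(H)^I}\Bigl(\varepsilon(\beta_\chi)\Bigl\|\frac{\dim\chi}{\#H}\Bigr\|\Bigr)^n.
\end{align*}
In the last step we used that restriction to $K_n$ multiplies Hasse invariants by $n$. The value at $n=0$ is $\sum_Ha_H\#\Irr(H)^I$. By Proposition \ref{prop:induction}, this is $\#\Irr(G)^I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crepant}]
By \cite[(1.1)]{Y17}, $\#_{\st}X_n$ is the number of $\FF_{q^n}$-points of the $\OO$-smooth locus of $Y$. Evaluate at $n=0$.
\end{proof}

\subsection{Examples for $S_3$ and $\ZZ/2\ZZ$}
Let $p=3$ and $G=S_3$, and let $V$ be the permutation lattice $\OO^3$ twisted by the sign character. Its reduction is the three-dimensional representation studied in \cite{TY}. Identify $V$ with $\OO[P]$, and use the basis $1$, $\sigma-\sigma^2$, $1+\sigma+\sigma^2$. A transposition $\tau$ acts on this basis with eigenvalues $-1,1,-1$. The set $J(1)$ consists of even integers, and $J(\tau)$ of odd ones. Formula \eqref{eq:v} gives
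\[
\bv_V(1,j)=\Bigl\lceil\frac j3\Bigr\rceil+\Bigl\lceil\frac j6\Bigr\rceil,\qquad
\bv_V(\tau,j)=1+\Bigl\lceil\frac j3-\frac12\Bigr\rceil+\Bigl\lceil\frac j6\Bigr\rceil.
\]
The tame torsors contribute $q^3+q^2$. The levels $1,2,4,5$ contribute $(q-1)(3q+1)$, and raising a level by $6$ divides its contribution by $q$. In characteristic $3$ the total is $q^3+4q^2+q$. Its Euler number is $6$, as in \cite{TY}.

Now let $K$ be a $3$-adic field containing $\zeta_3$. There are $e/2$ blocks of six levels below $3e$. The set $\mathcal K$ has one element, with $\bv_V^{\Kum}=1+3e/2$. Therefore
\[
\#_{\st}X=q^3+4q^2+q-q^{-e/2}(2q^2+q).
\]
As $e\to\infty$, this tends to the count in characteristic $3$. For every finite $e$, however, its value at $q=1$ is $3=\#\conj(S_3)$.

The count itself depends on the lattice, and not only on $V\otimes K$. Let $p=2$ and $G=\ZZ/2\ZZ$. For an integer $0\leq c\leq e$, let the generator act on $\OO^4$ by
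\[
\begin{pmatrix}1&1\\0&-1\end{pmatrix}\oplus\begin{pmatrix}1&t^c\\0&-1\end{pmatrix}.
\]
Then $\bv_V(1,2i-1)=i+\max(0,i-c)$. In characteristic zero we also have $\bv_V^{\Kum}=2e-c+1$. In either characteristic, Theorem \ref{thm:count} gives
\[
\#_{\st}X=q^4+q^3+c(q-1)q^3,\qquad e_{\st}(X)=2.
\]

\end{document}
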